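\documentclass[12pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}

\begin{document}

\title[Weak approximation for reductive groups]{On weak approximation for reductive groups over arbitrary valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a connected reductive group $G$ over any field $K$ and a finite set $S$ of absolute values of $K$, we show that $R$-equivalence is the only obstruction to weak approximation: a point of $\prod_{v\in S}G(K_v)$ is a limit of rational points as soon as it is $R$-equivalent to one. When $K$ has characteristic $0$ and the residue fields are perfect of cohomological dimension $\leq 1$, this gives a cohomological formula for the defect. We also prove Kneser's conjecture on simply connected groups at the geometric discrete valuations of function fields of complex threefolds and of curves over number fields.
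\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an {\it arbitrary} field and let $S$ be a finite nonempty set of pairwise inequivalent nontrivial absolute values of $K$. For $v\in S$, write $K_v$ for the completion of $K$ at $v$. Let $G$ be a connected reductive $K$-group, set $G(K_S)=\prod_{v\in S}G(K_v)$ and let $\overline{G(K)}$ be the closure of $G(K)$ in $G(K_S)$. The coset space
\[
A_S(G)=G(K_S)/\,\overline{G(K)}
\]
is the {\it defect of weak approximation}. Kneser \cite{kn} conjectured that it is trivial when $G$ is semisimple and simply connected, and Platonov conjectured the same for adjoint groups (see \cite[\S7.3]{pr}). In this generality both conjectures fail \cite{pl,bis}, which leaves the problem of determining $\overline{G(K)}$.

One obstruction comes from $R$-equivalence. For a field $E\supset K$, let $RG(E)$ be the group of points of $G(E)$ that can be joined to $1$ by a rational curve defined over $E$, and put $G(E)/R=G(E)/RG(E)$. As $RG(K_v)$ is open, weak approximation forces the map $G(K)/R\to\prod_{v}G(K_v)/R$ to be onto \cite[Theorem 8]{bis}. The converse is known for tori, by the flasque resolutions of Colliot-Th\'el\`ene and Sansuc \cite{cts}. It is also known over global fields \cite[Theorem 2.6]{th} and over certain two-dimensional fields \cite{cgp,bk}, where the groups involved can be computed. Over a general field it was proved for simply connected absolutely almost simple groups, by Gille \cite[Lemme 5.6 and Th\'eor\`eme 7.2]{gi2} in the isotropic case and very recently by Sawant \cite[Theorem 3]{saw} without isotropy. We establish it for all reductive groups, in every characteristic.

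\begin{theorem}\label{main}
The group $RG(K)$ is dense in $\prod_{v\in S}RG(K_v)$. Consequently
\[
\overline{G(K)}=G(K)\cdot\prod_{v\in S}RG(K_v),
\]
and $A_S(G)$ is the space of cosets of the image of $G(K)/R$ in $\prod_{v\in S}G(K_v)/R$.
\end{theorem}

For instance, $G$ has weak approximation as soon as each $G_{K_v}$ is a $K_v$-rational variety, whatever the birational type of $G$ over $K$.

Our proof, like Sawant's, deforms a rational curve by trivializing a torsor on a relative projective line. This device comes from work on the Grothendieck--Serre conjecture \cite{fp}. To deform the poles of the curve one has to adjoin auxiliary points to them. In the simply connected case the gluing data are products of unipotent elements, which can be taken trivial at the auxiliary points. In general a pole has an invariant in the algebraic fundamental group $\pi_1(G)$, and unipotent elements cannot produce it. We therefore accept unwanted poles. We construct {\it two} deformable curves with the same unwanted poles, the second by transplanting the polar parts of the first, and take their quotient.

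In Section \ref{defect} we compute $A_S(G)$ in two situations. If $v$ is discrete, let $k_v$ denote its residue field and $I_v$ the inertia group of $K_v$.

\begin{theorem}[=Theorem \ref{dim1}]
Assume that $K$ has characteristic $0$ and that every $v\in S$ is discrete, with $k_v$ perfect of cohomological dimension $\leq 1$. Let $D$ be the flasque torus in a flasque resolution of $G$. Then $\overline{G(K)}$ is normal in $G(K_S)$ and
\[
A_S(G)\simeq\operatorname{Coker}\Big[G(K)\to\bigoplus_{v\in S}H^1\big(k_v,X_*(D)_{I_v}\big)\Big].
\]
If $G$ is adjoint, then $A_S(G)$ is trivial.
\end{theorem}

We do not know whether $\overline{G(K)}$ is always normal. Corollary \ref{normal} shows that this question is equivalent to the open problem of the commutativity of $G(E)/R$.

In Section \ref{sc} we prove that simply connected groups over $k((t))$ have trivial $R$-equivalence for a class of two-dimensional fields $k$. This gives the following case of Kneser's conjecture.

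\begin{corollary}[=Corollary \ref{kneser}]
Let $K$ be the function field of a variety of dimension $\leq 3$ over an algebraically closed field of characteristic $0$, or of a curve over a number field. Let $S$ consist of discrete valuations which are trivial on the constants. Then $A_S(G)$ is trivial for every semisimple simply connected $K$-group $G$.
\end{corollary}

\section{Preliminaries}

\subsection{Notation and Conventions}
Reductive groups are connected. The field $K$ is infinite, since $S\neq\emptyset$. For a field $E\supset K$, the normal subgroup $RG(E)$ of $G(E)$ consists of the values $\rho(0)$, where $\rho\in G(E(t))$ is regular at $0$ and $\infty$ and $\rho(\infty)=1$. The cocharacter module of a torus $T$ is written $X_*(T)$.

The use of varying maximal tori in approximation problems goes back to Kneser \cite{kn} and Harder \cite{ha}. We need it in the following form.

\begin{lemma}\label{W}
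There exist a nonempty open subset $W$ of an affine space over $K$ and a $K$-morphism $\varphi\colon W\to G$ such that, for every field $E\supset K$, the following hold.
\begin{enumerate}
\item[(i)] $1\in\varphi(W(E))\subset RG(E)$, and $RG(E)$ is Zariski dense in $G_E$.
\item[(ii)] If $E$ is complete for a nontrivial absolute value, then $RG(E)$ is open in $G(E)$, and the closure of $\varphi(W(E))$ contains $\lambda(E^*)$ for every $E$-homomorphism $\lambda\colon\G_{m,E}\to G_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variety of maximal tori of $G$ is $K$-rational \cite[XIV, Th\'eor\`eme 6.1]{sga3}. Let $U$ be a dense open subset of it which is isomorphic to an open subset of an affine space, and let $T\to U$ be the universal torus. It is split by a connected finite \'etale Galois cover of $U$, with group $\Gamma$ say. Consider the surjection of $\Gamma$-lattices
\[
P=\bigoplus_{\Gamma'\subset\Gamma}\Z[\Gamma/\Gamma']\otimes X_*(T)^{\Gamma'}\longrightarrow X_*(T),
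\]
where $\Gamma'$ runs over the subgroups of $\Gamma$ and $\Gamma$ acts on the first tensor factors. It is surjective on $\Gamma'$-invariants for every $\Gamma'$. Let $W$ be the $U$-torus with cocharacter module $P$. It is a product of Weil restrictions of $\G_m$, hence is open in a vector bundle over $U$. After shrinking $U$, it is open in an affine space. Let $\varphi$ be the composite $W\to T\to G$.

The first arrow is smooth. The second is generically smooth, since for a maximal torus $T_0$ the conjugation map $G\times T_0\to G$ is smooth at $(1,s)$ when $s$ is regular. Thus $\varphi$ is generically smooth. The unit section of $W\to U$ is mapped to $1$, and any two points of $W(E)$ lie on a line. This proves (i).

Let $E$ be complete. By the implicit function theorem, $\varphi(W(E))$ has nonempty interior, so the subgroup $RG(E)$ is open. Next, $\lambda$ factors through a maximal $E$-torus $T_0$. The condition $gT_0g^{-1}\in U$ defines a dense open subscheme of $G_E$, whose $E$-points are dense in $G(E)$. For such a point $g$, the cocharacter $g\lambda g^{-1}$ lifts to the fibre of $W$, by the choice of $P$. Hence $g\lambda(E^*)g^{-1}\subset\varphi(W(E))$. Now let $g$ tend to $1$.
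\end{proof}

\subsection{Two Local Decompositions}
Let $\OO\supset K$ be a complete discrete valuation ring with fraction field $E$ and uniformizer $\pi$. Write $G(E)^c$ for the subgroup of $G(E)$ generated by the groups $\lambda(E^*)$, where $\lambda$ runs over all $E$-homomorphisms $\G_{m,E}\to G_E$.

\begin{lemma}\label{local}\indent
\begin{enumerate}
\item[(i)] Each element of $G(E)$ has the form $b\,\lambda(\pi)$, with $b\in G(\OO)$ and $\lambda\colon\G_{m,\OO}\to G_{\OO}$ a homomorphism.
\item[(ii)] For any such $\lambda$, each element of $G(\OO)$ has the form $ez$, where $e\in G(\OO)\cap G(E)^c$ and $z\in G(\OO)$ centralizes $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cartan decomposition (see \cite[4.4.3]{bt1} or \cite{ahh}), each element can be written $b_1\lambda(\pi)b_2$ with $b_1,b_2\in G(\OO)$. Replacing $\lambda$ by $b_2^{-1}\lambda b_2$ gives (i).

Let $Z$ be the centralizer of $\lambda$ and let $U^{\pm}$ be the unipotent radicals of the parabolic subgroups attached to $\lambda^{\pm1}$. Since $\OO$ is local, we have
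\[
G(\OO)=U^+(\OO)\,U^-(\OO)\,U^+(\OO)\,Z(\OO)
\]
by \cite[XXVI, Corollaire 5.2]{sga3}. It remains to see that $U^{\pm}(E)\subset G(E)^c$. The group $U^{\pm}(E)$ has a finite central series whose quotients are $E$-vector spaces, on each of which $\lambda(\pi)$ acts as a scalar $\pi^n$ with $n\neq0$. As $1-\pi^n\neq 0$, induction along this series shows that each element of $U^{\pm}(E)$ has the form $(u\lambda(\pi)u^{-1})\lambda(\pi)^{-1}$ with $u\in U^{\pm}(E)$. Both factors lie in $G(E)^c$.
\end{proof}

\subsection{Torsors on the Projective Line}
The next lemma is a form of the well-known rigidity of the trivial torsor (compare \cite{fp}).

\begin{lemma}\label{rigid}
Let $A$ be a local $K$-algebra with residue field $F$, let $\mathcal E$ be a $G$-torsor over $\PP^1_A$ and let $\sigma$ be a section of $\mathcal E$ over $\PP^1_F$. Then each lift of $\sigma(\infty)$ to $\mathcal E_\infty(A)$ is the value at $\infty$ of a section of $\mathcal E$ which lifts $\sigma$.
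\end{lemma}

\begin{proof}
The functor of sections of $\mathcal E$ is represented by an $A$-scheme $Y$, locally of finite presentation. Evaluation at $\infty$ defines a morphism $Y\to\mathcal E_\infty$. It is a monomorphism, because $G(\PP^1_{A'})=G(A')$ for every $A$-algebra $A'$. It is also formally \'etale. Indeed, the problem of lifting a section across a square-zero ideal $J$, with prescribed value at $\infty$, is governed by $H^0$ and $H^1$ of the sheaf $\operatorname{Lie}(G)\otimes J\otimes\OO(-1)$, and both groups vanish. Hence $Y\to\mathcal E_\infty$ is an open immersion. The given point of $\mathcal E_\infty(A)$ sends the closed point of $\operatorname{Spec}A$ into $Y$, so it lies in $Y(A)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Until the end of the proof of Proposition \ref{lift}, $A$ is a local $K$-algebra with residue field $F$, and a bar denotes reduction modulo its maximal ideal. Call $q\in A[t]$ {\it admissible} if it is monic and $q(0)\in A^*$. Its zero locus $V(q)$ is then closed in $\PP^1_A$ and misses the sections $0$ and $\infty$. Set
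\[
B=\{p/q\;:\;p,q\in A[t],\ q\text{ admissible},\ \deg p\leq\deg q\}.
\]
Thus $G(B)$ is the union of the groups $G(\PP^1_A-V(q))$. Reduction maps $B$ onto the ring $\overline B\subset F(t)$ of functions which are regular at $0$ and $\infty$. An element of $B$ with invertible reduction is invertible, so the kernel of $B\to\overline B$ lies in the Jacobson radical. Define
\[
\Lambda=\operatorname{Im}\big[G(B)\to G(\overline B)\big]\subset G(F(t)).
\]
For a closed point $x$ of $\A^1_F-\{0\}$, let $p_x\in F[t]$ be the corresponding monic irreducible polynomial, $\OO_x$ the completed local ring and $F_x$ its fraction field. The residue field of $x$ may be inseparable over $F$.

\begin{lemma}\label{dense}
For every finite set $\Sigma$ of closed points of $\A^1_F-\{0\}$, the closure of $\Lambda$ in $\prod_{x\in\Sigma}G(F_x)$ contains $\prod_{x\in\Sigma}G(F_x)^c$.
\end{lemma}

\begin{proof}
Let $\varphi\colon W\to G$ be as in Lemma \ref{W}. Since $W$ is open in an affine space, the map $W(B)\to W(\overline B)$ is onto. Hence $\varphi(W(\overline B))\subset\Lambda$. Moreover, $W(\overline B)$ is dense in $\prod_{x\in\Sigma}W(F_x)$. To see this, apply weak approximation in $F(t)$ at $\Sigma\cup\{0,\infty\}$, approximating a point of $W(F)$ at $0$ and at $\infty$. Thus the closure of $\Lambda$ is a closed subgroup containing $\prod_x\varphi(W(F_x))$. Each factor of this product contains $1$, and we conclude by Lemma \ref{W}(ii).
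\end{proof}

The following proposition says that $\Lambda$ is stable under permutations of polar parts.

\begin{proposition}\label{move}
Let $q$ be admissible and let $\widetilde\delta\in G(\PP^1_A-V(q))$ have reduction $\delta$. Let $Z$ be a finite set of closed points of $\A^1_F-\{0\}$ which contains the zeros of $\overline q$. Let $\iota$ be a permutation of $Z$ and, for $z\in Z$, let $\theta_z\colon\OO_{\iota z}\to\OO_z$ be an isomorphism of $F$-algebras, extended to the fraction fields. Assume that $\delta'\in G(\PP^1_F-Z)$ satisfies $\delta'(\infty)=\delta(\infty)$ and
\begin{equation}\label{polar}
\delta'^{\,-1}\,\theta_z(\delta)\in G(\OO_z)\qquad(z\in Z).
\end{equation}
Then $\delta'$ lifts to an element $\widetilde\delta'\in G(B)$ with $\widetilde\delta'(\infty)=\widetilde\delta(\infty)$.
\end{proposition}

\begin{proof}
We may assume that $Z\neq\emptyset$. After multiplying $q$ by monic lifts of the $p_z$, we may write $\overline q=\prod_{z\in Z}p_z^{\,n_z}$ with all $n_z\geq1$.

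We first replace the $\theta_z$ by a single polynomial substitution. For $N\geq2$, choose $\chi\in F[t]$ with $\chi\equiv\theta_z(t)$ modulo $p_z^N\OO_z$ for all $z\in Z$. Then $\chi$ maps $z$ to $\iota z$. The induced map $\OO_{\iota z}\to\OO_z$ agrees with $\theta_z$ modulo $p_z^2$, so it is an isomorphism. Now $\theta_z(\delta)$ and $\delta\circ\chi$ are the values of the $F$-morphism $\delta$ at the $F_z$-points $\theta_z(t)$ and $\chi$ of the line. Since $G(\OO_z)$ is open in $G(F_z)$, for $N$ large \eqref{polar} gives
\begin{equation}\label{polar2}
\delta'^{\,-1}\cdot(\delta\circ\chi)\in G(\OO_z)\qquad(z\in Z).
\end{equation}
Put $r=\prod_{z\in Z}p_z^{\,n_{\iota z}}$. The polynomial $\overline q(\chi)$ has order exactly $n_{\iota z}$ at $z$. Hence $\overline q(\chi)/r$ is a polynomial prime to $r$, and $t\mapsto\chi$ induces an isomorphism
\begin{equation}\label{iso}
F[t]/(\overline q)\overset{\sim}{\longrightarrow}F[t]/(r).
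\end{equation}

Next we lift \eqref{iso}. Let $f\in A[t]/(q)$ be a lift of the preimage of $t$ under \eqref{iso}, and let $n=\deg q$. By Nakayama's lemma, $1,f,\dots,f^{n-1}$ is an $A$-basis of $A[t]/(q)$. So there are a monic lift $q'$ of $r$ and an isomorphism $A[t]/(q)\to A[t]/(q')$ which sends $f$ to $t$ and lifts \eqref{iso}. As $0\notin Z$, the polynomial $q'$ is admissible. Let $\widetilde\chi\in A[t]$ represent the image of $t$. Its reduction is congruent to $\chi$ modulo $r$. After adding a multiple of $q'$, we may assume that its reduction equals $\chi$. We have
\[
q(\widetilde\chi)=q'q''
\]
for some $q''\in A[t]$. The reduction of $q''$ is prime to $r$, so $q''$ is invertible in the finite $A$-algebra $A[t]/(q')$.

It follows that $U'=\PP^1_A-V(q')$ and $U''=\A^1_A-V(q'')$ cover $\PP^1_A$. On their intersection we have the element
\[
h=\widetilde\delta\circ\widetilde\chi\in G\big(A[t][1/q'q'']\big).
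\]
Let $\mathcal E$ be the $G$-torsor over $\PP^1_A$ with transition function $h$. Its sections correspond to the factorizations $h=h'h''$ with $h'\in G(U')$ and $h''\in G(U'')$. Over $F$ there is such a factorization, namely
\[
\overline h=\delta'\cdot\big(\delta'^{\,-1}\cdot(\delta\circ\chi)\big).
\]
Indeed, the second factor is regular on $Z$ by \eqref{polar2}, and $\delta'$ and $\delta\circ\chi$ are both regular at the remaining points of $U''_F$. Since $\widetilde\delta(\infty)$ lifts $\delta'(\infty)$, Lemma \ref{rigid} lifts this factorization to one with $h'(\infty)=\widetilde\delta(\infty)$. Take $\widetilde\delta'=h'$.
\end{proof}

For simply connected absolutely almost simple groups, the lifting of $g$ in the next statement is \cite[Theorem 2]{saw}.

\begin{proposition}\label{lift}
For every $g\in RG(F)$ there exists $\eta\in G(B)$ such that $\eta(\infty)=1$ and $\eta(0)\in G(A)$ reduces to $g$.
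\end{proposition}

\begin{proof}
Choose $\rho\in G(\overline B)$ with $\rho(0)=g$ and $\rho(\infty)=1$, and put $\gamma_1(t)=\rho\big(t^2/(t-1)\big)$. Then $\gamma_1(0)=g$ and $\gamma_1(1)=\gamma_1(\infty)=1$. Let $\Sigma_1$ be the finite set of closed points where $\gamma_1$ is not regular. For $c\in F^*$, the automorphism $\psi(t)=1+c/t$ of $\PP^1_F$ sends $0$ to $\infty$ and $\infty$ to $1$. Since $F$ is infinite, we can choose $c$ different from $\alpha(\beta-1)$ for all geometric points $\alpha,\beta$ of $\Sigma_1$. Then $\Sigma_2=\psi^{-1}(\Sigma_1)$ is disjoint from $\Sigma_1\cup\{0,\infty\}$. The element $\gamma_2=\gamma_1\circ\psi$ is regular outside $\Sigma_2$, and $\gamma_2(0)=\gamma_2(\infty)=1$. It suffices to lift $\gamma_2^{-1}\gamma_1$ to an element of $G(B)$ with value $1$ at $\infty$.

Let $x\in\Sigma_1$ and $y=\psi^{-1}(x)$, and let $\psi^*\colon F_x\to F_y$ be the induced isomorphism. Consider the following conditions on a pair $(d_x,d_y)\in G(F_x)\times G(F_y)$:
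\begin{enumerate}
\item[(a)] $d_x\gamma_1^{-1}\in G(\OO_x)$,
\item[(b)] $d_y\in G(\OO_y)$,
\item[(c)] $(d_y\gamma_1^{-1}\gamma_2)^{-1}\,\psi^*(d_x)\in G(\OO_y)$.
\end{enumerate}
They define an open set. We claim that this set meets $G(F_x)^c\times G(F_y)^c$.

By Lemma \ref{local}(i), we have $\gamma_1=b\,\lambda(p_x)$ in $G(F_x)$, with $b\in G(\OO_x)$ and $\lambda$ defined over $\OO_x$. Put $d_x=\lambda(p_x)$, so that (a) holds. In $G(F_y)$ we have $\gamma_2=\psi^*(b)\psi^*(d_x)$, while $\gamma_1\in G(\OO_y)$. By Lemma \ref{local}(ii), $\gamma_1^{-1}\psi^*(b)=ez$, where $e\in G(\OO_y)\cap G(F_y)^c$ and $z\in G(\OO_y)$ centralizes $\psi^*\lambda$. Put $d_y=e^{-1}$, so that (b) holds. Then
\[
d_y\gamma_1^{-1}\gamma_2=z\,\psi^*(d_x)=\psi^*(d_x)\,z,
\]
which gives (c) and proves the claim.

By Lemma \ref{dense}, there is $\delta\in\Lambda$ such that the pair $(\delta,\delta)$ satisfies (a), (b) and (c) for every $x\in\Sigma_1$. Let $\widetilde\delta\in G(\PP^1_A-V(q))$ be a lift of $\delta$, with $q$ admissible, and set
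\[
\delta'=\delta\gamma_1^{-1}\gamma_2,\qquad Z=V(\overline q)\cup\Sigma_1\cup\Sigma_2.
\]
Then $\delta'$ is regular outside $Z$ and $\delta'(\infty)=\delta(\infty)$. Let $\iota$ exchange $x$ and $\psi^{-1}(x)$ for each $x\in\Sigma_1$, and fix the other points of $Z$. We define $\theta_z$ and check \eqref{polar} case by case.
\begin{itemize}
\item For $z\in\Sigma_2$, let $\theta_z=\psi^*$. Then \eqref{polar} is condition (c).
\item For $z\in\Sigma_1$, let $\theta_z=(\psi^*)^{-1}$. Then $\delta'\in G(\OO_z)$ by (a), and $\theta_z(\delta)\in G(\OO_z)$ by (b).
\item For the other points, let $\theta_z$ be the identity. Then $\delta'^{\,-1}\delta=\gamma_2^{-1}\gamma_1$ is regular at $z$.
\end{itemize}
Proposition \ref{move} now provides a lift $\widetilde\delta'$ of $\delta'$ with $\widetilde\delta'(\infty)=\widetilde\delta(\infty)$. The element $\eta=(\widetilde\delta')^{-1}\widetilde\delta$ lifts $\gamma_2^{-1}\gamma_1$, and $\eta(\infty)=1$.
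\end{proof}

We can now prove the theorem. Fix $v\in S$ and $g\in RG(K_v)$. Let $A$ be the localization of the polynomial ring $K[X_a:a\in K_v]$ at the kernel of the $K$-homomorphism $X_a\mapsto a$. It is a local $K$-algebra with residue field $K_v$. Let $\eta\in G(\PP^1_A-V(q))$ be given by Proposition \ref{lift}.

Only finitely many variables and denominators occur in $q$ and $\eta$. Hence these data are defined over an open subset $\Omega$ of some $\A^n_K$, on which $q(0)$ is invertible, and the residue map of $A$ defines a point $a\in\Omega(K_v)$. We obtain a $K$-morphism
\[
\eta\colon Y=(\Omega\times\PP^1)-V(q)\longrightarrow G
\]
which equals $1$ on $\Omega\times\{\infty\}$ and satisfies $\eta(a,0)=g$. Each point $(u,c)\in Y(K)$ is joined to $(u,\infty)$ by a rational curve in $Y$, so $\eta(Y(K))\subset RG(K)$.

Choose $u_0\in\Omega(K)$. Since $Y$ is open in $\A^n\times\PP^1$, it has $K$-points arbitrarily close to $(a,0)$ at $v$ and to $(u_0,\infty)$ at the other elements of $S$. Therefore the closure of $RG(K)$ contains the point whose component at $v$ is $g$ and whose other components are $1$. This closure is a group, so it contains $\prod_{v\in S}RG(K_v)$.

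By Lemma \ref{W}(ii), $\prod_vRG(K_v)$ is an open normal subgroup of $G(K_S)$. Thus $G(K)\cdot\prod_vRG(K_v)$ is an open, hence closed, subgroup. It contains $G(K)$ and is contained in $\overline{G(K)}$, so it equals $\overline{G(K)}$. The description of $A_S(G)$ follows, and Theorem \ref{main} is proved.

\begin{remark}
The proof of the density of $RG(K)$ uses only that the $K_v$ are topological fields and that $K$ is dense in their product. It therefore applies also to pairwise independent Krull valuations, the setting of \cite[Theorem 3]{saw}.
\end{remark}

\section{The Defect of Weak Approximation}\label{defect}

By \cite[Proposition-D\'efinition 3.1]{ct}, a reductive group $H$ over a field $k$ has a {\it flasque resolution}. This is a central extension $1\to D\to H'\to H\to1$ in which $H'$ is an extension of a quasi-trivial torus $Q$ by a semisimple simply connected group, and $D$ is a torus such that $H^1(k',X_*(D))=0$ for all finite separable $k'/k$. There is an exact sequence of Galois modules \cite[Proposition 6.2]{ct}
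\begin{equation}\label{pi1}
0\to X_*(D)\to X_*(Q)\to\pi_1(H)\to0.
\end{equation}

Call a field $k$ {\it good} if it has characteristic $0$ and cohomological dimension $\leq2$ and if, over each finite extension of $k$, period and index of Brauer classes coincide and all groups of type $E_8$ are split. The $p$-adic fields are good. So is every extension of transcendence degree $\leq2$ of an algebraically closed field of characteristic $0$, by \cite{dj}, \cite{dhs} and passage to the limit.

The next proposition collects known results.

\begin{proposition}\label{known}
Let $k$ be a good field or a number field. Then the connecting map of a flasque resolution induces an isomorphism $H(k)/R\simeq H^1(k,D)$.
\end{proposition}

\begin{proof}
Let $k$ be good. The factors of type $E_8$ are direct factors of $H$. They are Weil restrictions of split groups, hence rational, and may be discarded. For groups without such factors the assertion is \cite[Th\'eor\`eme 8.4]{ct}; see also \cite{cgp,bk}.

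Let $k$ be a number field, and let $H^{\rm sc}$ be the simply connected cover of the derived group of $H$. By \cite{gi1} and \cite[Th\'eor\`eme 9.3]{ct}, the sequence
\[
H^{\rm sc}(k)/R\to H(k)/R\to H^1(k,D)\to0
\]
is exact. It remains to see that $H(k)/R=1$ when $H$ is simply connected, and by Weil restriction we may take $H$ absolutely almost simple. Let $S_0$ be the finite set of nonarchimedean places where $H$ is anisotropic. The Margulis--Platonov conjecture, whose last cases are settled in \cite{mp}, states that each noncentral normal subgroup of $H(k)$ is the inverse image of an open normal subgroup of $\prod_{v\in S_0}H(k_v)$. This applies to $RH(k)$. By Theorem \ref{main} and the case of $p$-adic fields, $RH(k)$ is dense in that product. Hence $RH(k)=H(k)$.
\end{proof}

\begin{corollary}\label{perm}
Let $k$ be a good field or a number field. Assume that there is an exact sequence $0\to P_1\to P_0\to\pi_1(H)\to0$ in which $P_0$ and $P_1$ are permutation lattices. Then $H(k)/R=1$.
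\end{corollary}

\begin{proof}
By \eqref{pi1}, the fibre product of $P_0$ and $X_*(Q)$ over $\pi_1(H)$ is an extension of $P_0$ by $X_*(D)$, and also of $X_*(Q)$ by $P_1$. Both extensions split, by Shapiro's lemma. Thus $X_*(D)\oplus P_0\simeq X_*(Q)\oplus P_1$. So $D$ is a direct factor of a quasi-trivial torus, and $H^1(k,D)=0$.
\end{proof}

\begin{theorem}\label{dim1}
Assume that $K$ has characteristic $0$ and that every $v\in S$ is discrete, with $k_v$ perfect of cohomological dimension $\leq 1$. Let $D$ be the flasque torus in a flasque resolution of $G$. Then $\overline{G(K)}$ is normal in $G(K_S)$ and
\[
A_S(G)\simeq\operatorname{Coker}\Big[G(K)\to\bigoplus_{v\in S}H^1\big(k_v,X_*(D)_{I_v}\big)\Big].
\]
If $G$ is adjoint, then $A_S(G)$ is trivial.
\end{theorem}

\begin{proof}
The field $K_v$ has cohomological dimension $\leq2$ \cite[II, \S4.3]{se}. Its Brauer group is $H^1(k_v,\Q/\Z)$, so a class of period $n$ is split by an unramified cyclic extension of degree $n$. Groups of type $E_8$ over $K_v$ are split by \cite[Th\'eor\`eme 4.7]{bt3}. The same holds over finite extensions, so $K_v$ is good. Therefore $G(K_v)/R\simeq H^1(K_v,D)$ by Proposition \ref{known}.

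Under our hypothesis on $k_v$, Bertapelle and Gonz\'alez-Avil\'es \cite[Theorem 1.2]{bg} give a canonical isomorphism $H^1(K_v,T)\simeq H^1(k_v,X_*(T)_{I_v})$ for every $K_v$-torus $T$. Taking $T=D$ defines the map in the statement, and the first assertion follows from Theorem \ref{main}.

If $G$ is adjoint, then $\pi_1(G)$ is the quotient of the coweight lattice by the coroot lattice. The action of the Galois group on the Dynkin diagram permutes the fundamental coweights and the simple coroots. Hence $G(K_v)/R=1$ by Corollary \ref{perm}.
\end{proof}

For constant groups over a rational function field, no hypothesis on the residue fields is needed.

\begin{proposition}\label{const}
Let $H$ be a reductive group over an infinite field $k$, let $K=k(t)$ and let $S$ be a finite nonempty set of closed points of $\PP^1_k$. Then $\overline{H(K)}$ is the inverse image, under specialization, of the diagonal image of $H(k)/R$ in $\prod_{v\in S}H(k_v)/R$.
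\end{proposition}

\begin{proof}
The map $H(k)/R\to H(K)/R$ is bijective \cite[Chapter 6]{vo}. Specialization gives isomorphisms $H(K_v)/R\simeq H(k_v)/R$, compatible with the maps from $H(k)$; see \cite[Theorem 8.14]{gs} or \cite[Theorem 2.4]{ce}. Now apply Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{normal}
The following assertions are equivalent.
\begin{enumerate}
\item[(i)] $\overline{G(K)}$ is normal in $G(K_S)$ for all $K$, $S$ and $G$.
\item[(ii)] $H(k)/R$ is abelian for every reductive group $H$ over every infinite field $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{main} shows that (ii) implies (i). For the converse, take $S=\{0,\infty\}$ in the proposition. The diagonal of $H(k)/R\times H(k)/R$ is normal only if $H(k)/R$ is abelian.
\end{proof}

\section{Simply Connected Groups}\label{sc}

Let $k$ be a field of characteristic $0$, and set $\OO=k[[t]]$ and $L=k((t))$. Until Theorem \ref{loc}, $G$ is a semisimple simply connected $L$-group. Let $x$ be a point of its building, $\mathscr P$ the corresponding parahoric $\OO$-group scheme and $H$ the maximal reductive quotient of the connected group $\mathscr P_k$. We use Bruhat--Tits theory as in \cite{bt2} and \cite{ti}.

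\begin{lemma}\label{res}
There is an exact sequence $0\to P_1\to P_0\to\pi_1(H)\to0$ in which $P_0$ and $P_1$ are permutation lattices.
\end{lemma}

\begin{proof}
Let $L^{\rm nr}$ be the maximal unramified extension of $L$. By \cite[5.1.12]{bt2}, there is an $L$-torus $T\subset G$ which becomes a maximal split torus over $L^{\rm nr}$ and whose apartment contains $x$. It reduces to a maximal torus of $H$ with the same cocharacter module $Y$. Let $\Psi$ be the system of affine roots over $L^{\rm nr}$. For $\alpha\in\Psi$, let $\alpha^\vee\in Y$ be the coroot of the gradient of $\alpha$. Every relative root is such a gradient. The set $\Psi_x$ of affine roots which vanish at $x$ is identified with the root system of $H$, compatibly with coroots \cite[3.5.1]{ti}. The same holds at every point of the apartment, so $\Psi$ is reduced.

The group $G$ is quasi-split over $L^{\rm nr}$ and simply connected. Hence $Y$ has a basis consisting of the sums over the inertia orbits of absolute simple coroots. Each such sum is a relative coroot. Thus the $\alpha^\vee$ generate $Y$.

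Choose an alcove $C$ whose closure contains $x$. Let $\Delta$ be the corresponding basis of $\Psi$ and $\Pi$ the set of connected components of its diagram. Each affine root is conjugate to an element of $\Delta$ under the group generated by the reflections in $\Delta$. Therefore $\alpha\mapsto\alpha^\vee$ defines a surjection $\Z[\Delta]\to Y$. Its kernel has a basis indexed by $\Pi$: each component carries a unique primitive relation with positive coefficients. The set $\Delta_x=\Delta\cap\Psi_x$ is a basis of $\Psi_x$, and it omits at least one vertex of each component. Dividing by the coroots of $H$, we obtain an exact sequence
\begin{equation}\label{affine}
0\to\Z[\Pi]\to\Z[\Delta-\Delta_x]\to\pi_1(H)\to0.
\end{equation}

The Galois group of $k$ acts on the apartment, preserving $\Psi$ and fixing $x$. For each of its elements $\sigma$, there is a unique $w_\sigma$ in the Weyl group of $\Psi_x$ such that $w_\sigma\sigma C=C$. Then $\sigma\mapsto w_\sigma\sigma$ is an action which permutes $\Delta$, $\Delta_x$ and the primitive relations. Since $w_\sigma$ acts trivially on $\pi_1(H)$, the sequence \eqref{affine} is equivariant.
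\end{proof}

\begin{lemma}\label{levi}
There is a homomorphism $H_{\OO}\to\mathscr P$ whose special fibre is a section of $\mathscr P_k\to H$.
\end{lemma}

\begin{proof}
As $k$ has characteristic $0$, a section $s_1\colon H\to\mathscr P_k$ exists and $H$ is linearly reductive. Since $\mathscr P$ is smooth and $H^2(H,\operatorname{Lie}\mathscr P_k)=0$, the map $s_1$ lifts to compatible homomorphisms $s_m$ over the rings $\OO/t^m$ \cite[III, \S2]{sga3}. Embed $\mathscr P$ as a closed subgroup of some $\mathrm{GL}_{n,\OO}$. Since $H^1(H,\mathfrak{gl}_n)=0$, we find inductively compatible elements $g_m\in\mathrm{GL}_n(\OO/t^m)$ with $s_m=g_ms_1g_m^{-1}$. Let $g\in\mathrm{GL}_n(\OO)$ be their limit, and consider $gs_1g^{-1}\colon H_{\OO}\to\mathrm{GL}_{n,\OO}$. The equations of $\mathscr P$ pull back into $\bigcap_mt^m(k[H]\otimes_k\OO)=0$, so this homomorphism factors through $\mathscr P$.
\end{proof}

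\begin{lemma}\label{kernel}
The kernel of $\mathscr P(\OO)\to H(k)$ is contained in $RG(L)$.
\end{lemma}

\begin{proof}
Let $N$ be the order of the automorphism group of the root system of $G$. We first show that the exponent of $G(L)/R$ divides $N$. By Lemma \ref{W}(i), each class contains a regular semisimple element $g$. It lies in a maximal $L$-torus, which is split by an extension $L'/L$ of degree dividing $N$. So $g^N$ is the norm of an $L'$-point of a split torus, and hence lies in $RG(L)$.

Now let $g$ be in the kernel. Its reduction lies in the unipotent radical of $\mathscr P_k$, so it equals $u^N$ for a unipotent $u\in\mathscr P(k)$. Up to translation, the differential of the $N$-th power map at $u$ is $1+\operatorname{Ad}u+\dots+\operatorname{Ad}u^{N-1}$. All its eigenvalues equal $N$, so it is invertible. By Hensel's lemma, $g$ is an $N$-th power in $\mathscr P(\OO)$, and therefore $g\in RG(L)$.
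\end{proof}

\begin{theorem}\label{loc}
Let $k$ be a good field or a number field. Then $G(k((t)))/R=1$ for every semisimple simply connected group $G$ over $k((t))$.
\end{theorem}

\begin{proof}
Since $G$ is simply connected, $G(L)$ is generated by its parahoric subgroups \cite[5.2.9--5.2.12]{bt2}. So it suffices to show that $\mathscr P(\OO)\subset RG(L)$. By Lemma \ref{levi}, $\mathscr P(\OO)$ is generated by the kernel considered in Lemma \ref{kernel} and by the image of $H(k)$ under an $L$-homomorphism $H_L\to G$. Finally, $H(k)=RH(k)$ by Lemma \ref{res} and Corollary \ref{perm}.
\end{proof}

\begin{corollary}\label{kneser}
Let $K$ be the function field of a variety of dimension $\leq 3$ over an algebraically closed field of characteristic $0$, or of a curve over a number field. Let $S$ consist of discrete valuations which are trivial on the constants. Then $A_S(G)$ is trivial for every semisimple simply connected $K$-group $G$.
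\end{corollary}

\begin{proof}
We have $K_v\simeq k_v((t))$. In the first case $k_v$ has transcendence degree $\leq2$ over the constants, so it is good. In the second case it is a number field. Apply Theorems \ref{loc} and \ref{main}.
\end{proof}

\begin{remarks}\indent
\begin{enumerate}
\item[(a)] The same proof works for any field $K$, provided that each $v\in S$ is discrete and that $k_v$ is a good field or a number field. Since $G$ is simply connected here, \cite[Theorem 3]{saw} may be used in place of Theorem \ref{main}. For groups of inner type $A$, Theorem \ref{loc} is a vanishing statement for $SK_1$; compare \cite{so}.
\item[(b)] Theorem \ref{loc} fails for the three-dimensional field $k=\C(x,y,z)$. Let $\mathcal A$ be the biquaternion algebra $(x,y)\otimes(z,t)$ over $L=k((t))$. The scalar $\sqrt{-1}$ has reduced norm $1$. Over $\C((x))((y))((z))((t))$, the algebra $\mathcal A$ is a totally ramified division algebra in which every commutator has residue $\pm1$. Hence $\sqrt{-1}$ is nontrivial in $SK_1(\mathcal A)$, and this group equals $\mathrm{SL}_1(\mathcal A)(L)/R$ by Voskresenski\u{\i}'s theorem \cite{vo}.
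\end{enumerate}
\end{remarks}

\end{document}
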